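\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{algorithm}[theorem]{Algorithm}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\norm}[1]{\lVert #1\rVert}

\title{Beyond Independence: Robustly Learning Polytopes\\ with Large Facets in Polynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a polynomial-time algorithm that learns an unknown polytope $K\subset\R^d$ to total variation distance $O(\eps)$ from an $\eps$-corrupted sample of uniform points. The only assumption is that the cone from the centroid over each facet holds an $\Omega(1/d)$ fraction of the volume. The shape of $K$ and the number of its facets are unknown, and the facets may meet at arbitrary angles. The error is optimal up to a constant factor. For a general polytope, it grows by an additive term that measures the small facets. Such a guarantee was known for parallelepipeds, by work of Jia, Kothari and Vempala. Even without outliers, earlier polynomial-time algorithms relied on independent components or a closely related structure.

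The main new tool is a convex program that recovers facet normals of any logconcave distribution from a constant number of robustly estimated cumulants and one random Gaussian vector. We run it inside thinner and thinner slabs, and show that the errors of all the facets together sum to $O(\eps)$.
\end{abstract}

\section{Introduction}

Suppose we receive independent uniform points from an unknown polytope $K\subset\R^d$. We would like to output a polytope $\widehat K$ whose uniform distribution is close to that of $K$ in total variation distance. General convex bodies need $2^{\Omega(\sqrt d)}$ samples, while polytopes with polynomially many facets need only polynomially many \cite{GR09}. For such polytopes the difficulty is computational.

Frieze, Jerrum and Kannan \cite{FJK96} solved the problem for parallelepipeds (see also \cite{NR09}) and asked which other bodies can be learned efficiently. Anderson, Goyal and Rademacher \cite{AGR13} solved it for simplices, and reduced both simplices and affine images of $\ell_p$ balls to independent component analysis (ICA). We know of no earlier polynomial-time algorithm for a class of polytopes without such special structure. In the related problem with labeled examples, the algorithm of Patel and Vempala \cite{PV26} takes time $2^{\widetilde O(\sqrt d)}$ for polynomially many halfspaces. The agnostic learner of Diakonikolas, Kane and Ma \cite{DKM26} for logconcave distributions is polynomial in $d$ when the number of halfspaces is constant.

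We study the robust version of the problem, in the sense of \cite{DKK16,LRV16}. A sample is \emph{$\eps$-corrupted} if an adversary has inspected it and replaced at most an $\eps$ fraction of its points. Jia, Kothari and Vempala \cite{JKV23} showed that a parallelepiped can still be learned to error $O(\eps)$ in polynomial time. As they point out, robust estimates of the moments are not accurate enough for this. An error of $\eps$ in each facet of a cube can cost about $d\eps$ in total variation, so it is the \emph{sum} of the errors that must be $O(\eps)$.

\paragraph{The Role of Independence:}
The algorithm of \cite{JKV23} starts from robust ICA, and its local improvement step is analyzed through the product structure of the cube. Neither is available for a general polytope. There may be many more facet directions than dimensions, and they need not be critical points of any moment. Two facets may be so close to parallel that they look like one at all but very fine scales. The algorithm does not even know how many facets to look for.

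\paragraph{Our Result:}
We show that independence can be replaced by the requirement that the facets are not small. If $K$ has centroid $z$, define the \emph{size} of a facet $F$ by
\[
s(F)=d\cdot\frac{\vol(\operatorname{conv}(F\cup\{z\}))}{\vol(K)},
\qquad\text{and let}\qquad
\omega_\alpha(K)=\sum_{F:\ s(F)<\alpha}s(F).
\]
Sizes are affine invariant and sum to $d$.

\begin{theorem}\label{thm:main}
There is an absolute constant $C_0$, and for each $\alpha\in(0,1/2]$ a constant $C_\alpha$ and an algorithm, with the following property. Given $\eps\in(0,1/2)$ and an $\eps$-corrupted sample of $n=\lceil(d/\eps)^{C_\alpha}\rceil$ uniform points from any polytope $K\subset\R^d$, the algorithm runs in time $\operatorname{poly}(n)$ and, with probability at least $0.9$, outputs the inequalities of a polytope $\widehat K$ with
\[
d_{TV}(\widehat K,K)\le C_\alpha\,\eps+C_0\,\omega_\alpha(K).
\]
In particular, the error is $O(\eps)$ if every facet has size $\Omega(1)$.
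\end{theorem}

Error $\Omega(\eps)$ is unavoidable, because the adversary can make two cubes at distance $\eps/2$ look the same. To our knowledge, the polynomial running time is new even for uncorrupted samples.

If the affine symmetries of $K$ act transitively on its $m$ facets, then each has size $d/m$. So we obtain error $O(\eps)$ for all affine images of cubes, simplices and Birkhoff polytopes, and of the polytope of mean-zero $1$-Lipschitz functions on a connected edge-transitive graph of bounded degree. Sizes are preserved by Cartesian products, so all products of these bodies are covered too. The algorithm itself makes no use of symmetry.

Close to the simplex, no assumption on sizes is needed.

\begin{coro}\label{cor:few}
For all $q,\eta>0$ there are $\eps>0$ and a polynomial-time algorithm that learns every polytope in $\R^d$ with at most $d+q$ facets to error $\eta$ from an $\eps$-corrupted sample.
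\end{coro}

Most of the proof uses only logconcavity. Theorem~\ref{thm:list} takes a corrupted sample from an arbitrary unknown logconcave distribution. It returns a polynomial-size list that approximates all large facets of the support, with errors that sum to $O(\eps)$.

The result has three limitations. It says nothing when the small facets have large total size, as in the cross-polytope, so robust learning of all polytopes with polynomially many facets remains open. The constant $C_\alpha$ is large. Finally, $\widehat K$ need not have the combinatorial type of $K$, whereas \cite{JKV23} return a parallelepiped.

\subsection{Approach and techniques}

The first step finds a facet normal $a$ to constant accuracy. We use the cumulants of orders $3,\dots,D$ to define a seminorm $N$ on $\R^d$. When $N(z)$ is small, the distribution behaves along $z$ like an independent Gaussian. Adding a Gaussian would smooth out the jump of the density at a facet. Hence $a$ must be nearly uncorrelated with every such $z$, and this makes $a$ close to the shortest vector in any small $N$-ball that contains it. On the other hand, the Poincar\'e inequality gives $N(g)=O(\sqrt{\log d})$ for a standard Gaussian vector $g$. It follows that a suitably scaled Gaussian vector is $N$-close to $a$ with probability $d^{-O(1)}$. For the cube, $N$ is a multiple of the $\ell_\infty$ norm and the procedure is soft thresholding.

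The second step improves the accuracy. Given an estimate with error $\lambda$, we restrict the data to a slab of width $O(\lambda)$ around it and stretch the slab to constant width. The result is again logconcave and the facet is again large, so the first step halves the error. A packing lemma keeps the number of estimates under control, even when a cluster of nearly parallel facets splits. To stop the process at scale $\lambda$, the adversary must corrupt mass $\Omega(\lambda)$ in the slab. A check on pairs of slabs prevents it from using the same points against many facets.

The list may also contain hyperplanes that are not facets, and cutting along all of them could remove most of $K$. The third step therefore moves the hyperplanes in from far outside. It makes a cut only if the cut removes a noticeable volume.

Several ingredients come from earlier work. The check on pairs of slabs and the second-moment count that goes with it are from \cite{JKV23}. Shrinking slabs are the localization technique for learning halfspaces \cite{ABL17}. Gaussian contractions of tensors with bounded flattenings are used in \cite{MSS16}, and our Gaussian shift argument is the usual proof of the dual Sudakov inequality \cite{LT91}. Moment bounds from an iterated Poincar\'e inequality appear in \cite{KSt17,LL22}. Cumulants and Appell polynomials also play a central part in the recent proofs of the Kannan--Lov\'asz--Simonovits (KLS) conjecture \cite{BKL26,BK26}, a result on which we rely.

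\section{Preliminaries}

We assume $d\ge2$ and that all polytopes and logconcave distributions are full-dimensional. Running times count real arithmetic operations and draws of Gaussian or uniform numbers. We write $|\cdot|$ for the Euclidean norm of a vector or tensor.

An affine function $h(x)=b-a\cdot x$ has norm $\norm h=(|a|^2+b^2)^{1/2}$, and it is \emph{unit} if $|a|=1$. For $B\ge1$, a distribution is \emph{$B$-round} if its mean has length at most $B$ and its covariance lies between $B^{-1}I$ and $BI$. It is \emph{nearly isotropic} if its mean has length at most $0.1$ and its covariance lies between $0.9I$ and $1.1I$. The letters $c,C$ denote positive constants that may change from line to line. They never depend on $d$ or $\eps$.

\subsection{Robust Estimation}

\begin{theorem}[\cite{DKK17,SCV18}]\label{thm:mean}
There is a deterministic polynomial-time algorithm with the following guarantee. It is given $\sigma$, $\eps\le c$, and a finite multiset whose empirical distribution is within total variation distance $\eps$ of a distribution with covariance at most $\sigma^2I$. It returns the mean of that distribution up to Euclidean error $O(\sigma\sqrt\eps)$.
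\end{theorem}

\begin{theorem}[\cite{KS17}]\label{thm:whiten}
Given an $\eps$-corrupted sample of size at least $d^C$ from a logconcave $\mu$, with $\eps\le c$, one can compute in polynomial time an affine map that makes $\mu$ nearly isotropic with probability $0.99$.
\end{theorem}

This is the degree-four case of \cite[Theorem 1.2]{KS17}. That theorem estimates the mean in the Mahalanobis norm and the covariance multiplicatively, with error $O(\sqrt\eps)$. It requires a sum-of-squares proof of $\E(u\cdot X)^4\le C|u|^4$ in isotropic position. By Theorem~\ref{thm:kls} below, $C|M|^2-\Var(X^\top MX)$ is a positive semidefinite quadratic form in $M$, and substituting $M=uu^\top$ gives such a proof.

\subsection{Logconcave functions}

\begin{theorem}[KLS conjecture; {\cite[Theorem 1.1]{BKL26}}, see also \cite{BK26}]\label{thm:kls}
There is an absolute constant $C$ such that $\Var_\mu f\le C\norm{\Cov\mu}_{\rm op}\,\E_\mu|\nabla f|^2$ for every logconcave distribution $\mu$ and every locally Lipschitz $f$.
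\end{theorem}

We use the following standard facts; see \cite{LV07}.
\begin{itemize}
\item Logconcavity is preserved by affine maps and by conditioning on convex sets. If $\Omega\subset\R^{d+1}$ is convex and $\mu$ is logconcave or Lebesgue measure, then $t\mapsto\mu\{x:(x,t)\in\Omega\}$ is logconcave (Pr\'ekopa).
\item A logconcave density on $\R$ with variance $\sigma^2$ is at most $1/\sigma$ everywhere and at least $1/(8\sigma)$ at its mean. Each side of the mean has mass at least $1/e$.
\item The one- and two-dimensional marginals of a $B$-round logconcave distribution have density at most $Ce^{-|y|/C}$, where $C$ depends only on $B$.
\end{itemize}
The next lemma follows from these facts and is proved in the appendix.

\begin{lemma}\label{lem:slab}
Let $\mu$ be logconcave and $B$-round, let $h,h'$ be unit affine functions, and let $f\ne0$ be affine. The following hold with $C$ depending only on $B$.
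\begin{enumerate}
\item[(a)] $\mu(|h|\le\lambda,\ |f|\ge u\norm f)\le C\lambda e^{-u/C}$ for $u\ge0$. In particular, $\mu(|h|\le\lambda)\le C\lambda$.
\item[(b)] $\mu(|h|\le|f|)\le C\norm f$. Also $|\mu(h\in I)-\mu(h'\in I)|\le C\norm{h-h'}$ for every interval $I$.
\item[(c)] If $\norm{h-h'},\norm{h+h'}\ge\rho$ and $\lambda,\lambda'\le\rho/8$, then $\mu(|h|\le\lambda,\ |h'|\le\lambda')\le C\lambda\lambda'/\rho$.
\item[(d)] Every logconcave $\mu'$ with $d_{TV}(\mu,\mu')\le1/2$ is $C$-round.
\end{enumerate}
\end{lemma}

\subsection{Facets and polytopes}

Let $X\sim\mu$ be logconcave. A unit affine function $\ell$ is a \emph{$\beta$-facet} of $\mu$ if $\ell(X)\ge0$ almost surely and the density of $\ell(X)$ has right limit at least $\beta$ at $0$.

\begin{lemma}\label{lem:facet}
Let $\ell=b-a\cdot x$ be a $\beta$-facet of a $B$-round logconcave $\mu$. Then $|b|\le C$, and the density of $\ell(X)$ is at most $Ce^{-y/C}$ on $[0,\infty)$ and at least $c$ on $(0,c]$. Here $c,C$ depend only on $B,\beta$. If $\mu$ is nearly isotropic and $\beta\le1/10$, then $\E\ell\ge1/3$, $b\ge1/5$, and the density is at least $\beta$ on $(0,1/3]$.
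\end{lemma}

\begin{proof}
The bound on marginals gives $\beta\le Ce^{-|b|/C}$, and both upper bounds follow. Let $\sigma^2=\Var\ell$. The interval $[0,\E\ell]$ has mass at least $1/e$, so $\E\ell\ge\sigma/e$. By logconcavity, the density on this interval is at least $\min(\beta,1/(8\sigma))$.
\end{proof}

Now let $\mu$ be uniform on a polytope $K$ and nearly isotropic. Then $K$ contains a ball of radius $1/2$ and lies in the box $Q=[-2d,2d]^d$ \cite{KLS95}. If the unit function $\ell$ defines the facet $F$, then the density of $\ell(X)$ tends to $w(F)=\vol_{d-1}(F)/\vol(K)$ at $0$, and $s(F)=w(F)\E\ell$. Since $\E\ell\ge1/3$ and $w(F)\le Ce^{-\E\ell/C}$, we get
\begin{equation}\label{eq:size}
c\,s(F)^2\le w(F)\le3s(F).
\end{equation}

The following lemma turns errors in the facets into a bound on volume. We prove it in Section~\ref{sec:volume}.

\begin{lemma}\label{lem:volume}
Let $K$ be a nearly isotropic polytope, and let the unit functions $\ell_1,\dots,\ell_m$ define its facets of size at least $\alpha$. Let $h_i$ be unit affine functions, let $\lambda_i>0$, and put $\eta=\sum_i(\lambda_i+\norm{h_i-\ell_i})$ and $\omega=\omega_\alpha(K)$. There are absolute constants $c,C$ such that, if $\eta,\omega\le c$, then for all $t\ge1$,
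\[
\vol\{x\in Q:\ h_i(x)\ge-t\lambda_i\text{ for all }i\}\le e^{C(\omega+t\eta)}\vol(K).
\]
\end{lemma}

\section{Robustly Finding One Facet}\label{sec:one}

This section recovers any given large facet to constant accuracy, with inverse polynomial probability. The hypothesis on the input is deterministic, so that we can later apply the result to adaptively chosen parts of the sample.

\begin{theorem}\label{thm:guess}
For all $B,\beta,\eta$ there are constants $\eps_1>0$, $D$, $C_1$ and a randomized polynomial-time algorithm with the following property. Let $\pi$ be logconcave and $B$-round. Let $\tilde\pi$ be a distribution whose moments of degree at most $2D$ are within $d^{-C_1}$ of those of $\pi$. Given a multiset whose empirical distribution is within total variation distance $\eps_1$ of $\tilde\pi$, the algorithm outputs a unit affine function $h$ such that, for every $\beta$-facet $\ell$ of $\pi$,
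\[
\Pr[\norm{h-\ell}\le\eta]\ge d^{-C_1}.
\]
\end{theorem}

Let $X\sim\pi$. Its cumulant tensors are defined by $\Lambda(s)=\ln\E e^{s\cdot X}=\sum_{j\ge1}\langle\kappa_j,s^{\otimes j}\rangle/j!$, so $\kappa_2$ is the covariance. For symmetric tensors $\tau=(\tau_1,\tau_2,\dots)$, define symmetric tensor-valued polynomials $A_j^\tau$ by the formal identity
\begin{equation}\label{eq:appell}
\exp\Big(s\cdot x-\sum_{i\ge1}\frac{\langle\tau_i,s^{\otimes i}\rangle}{i!}\Big)=\sum_{j\ge0}\frac{\langle A_j^\tau(x),s^{\otimes j}\rangle}{j!}.
\end{equation}
The choice $\tau=\kappa$ gives the Appell polynomials $A_j$ of $\pi$.

For a tensor $T$ of order $p+q$, let $\norm T_{p,q}$ be its operator norm as a $d^p\times d^q$ matrix. Let $T[z]$ be its contraction with the vector $z$ in one index. Define the seminorm
\[
N(z)=\max_{3\le j\le D}\norm{\kappa_j[z]}_{1,j-2},
\]
and define $\widehat N$ in the same way from the estimates $\hat\kappa_j$ below.

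\begin{algorithm}\label{alg:guess}
\textbf{Parameters:} constants $D,\delta,C_2$.
\begin{enumerate}
\item \textbf{Robust Cumulants:} For $j=1,\dots,D$, apply Theorem~\ref{thm:mean} to the values of $\widehat A_j=A_j^{(\hat\kappa_1,\dots,\hat\kappa_{j-1},0,\dots)}$ on the input. Let $\hat\kappa_j$ be the symmetrized result.
\item \textbf{Random Center:} Draw $g\sim\mathcal N(0,I)$. Put $u=g/\varrho$, where $\varrho=C_2\sqrt{\ln d}/\delta$.
\item \textbf{Convex Program:} Find $v$ that minimizes $v^\top\hat\kappa_2v$, up to additive error $\delta$, subject to $\widehat N(v-u)\le\delta$.
\item \textbf{Return:} Output $b'-v\cdot x/|v|$, with $b'$ uniform in $[-C_2,C_2]$.
\end{enumerate}
If a step is undefined or exceeds its time bound, output any unit function.
\end{algorithm}

\subsection{Cumulants are bounded and can be estimated robustly}

\begin{lemma}\label{lem:cumulant}
There is $C=C(B,D)$ such that $\E A_j=0$ and $\E\langle U,A_j\rangle^2\le C|U|^2$ for $1\le j\le D$ and all tensors $U$. Moreover, $\norm{\kappa_{p+q}}_{p,q}\le C$ whenever $p,q\ge1$ and $p+q\le D$.
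\end{lemma}

\begin{proof}
Taking expectations in \eqref{eq:appell} gives $\E A_j=0$. We may take $U$ symmetric. Differentiating \eqref{eq:appell} gives $\partial_i\langle U,A_j\rangle=j\langle U[e_i],A_{j-1}\rangle$. By Theorem~\ref{thm:kls},
\[
\E\langle U,A_j\rangle^2\le CBj^2\sum_i\E\langle U[e_i],A_{j-1}\rangle^2 .
\]
Since $A_0=1$ and $\sum_i|U[e_i]|^2=|U|^2$, the first bound follows by induction.

By Cauchy--Schwarz, the matrices $\Gamma_{pq}=\E[A_p\otimes A_q]$ therefore have bounded norms $\norm{\cdot}_{p,q}$. Multiplying two copies of \eqref{eq:appell} and taking expectations gives
\[
\Lambda(s+t)-\Lambda(s)-\Lambda(t)=\ln\Big(1+\sum_{p,q\ge1}\frac{\langle\Gamma_{pq},s^{\otimes p}\otimes t^{\otimes q}\rangle}{p!\,q!}\Big).
\]
Compare the terms of degree $p$ in $s$ and $q$ in $t$. This writes $\kappa_{p+q}$ as a linear combination of Kronecker products $\Gamma_{p_1q_1}\otimes\dots\otimes\Gamma_{p_rq_r}$, each symmetrized in its row indices and in its column indices. The coefficients and the number of terms depend only on $p,q$. Operator norms multiply under Kronecker products, and symmetrization is an orthogonal projection. This proves the second bound.
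\end{proof}

\begin{lemma}\label{lem:estimate}
If $\eps_1$ is small enough and $C_1$ is then large enough, Step 1 gives $|\hat\kappa_j-\kappa_j|\le C(B,D)\sqrt{\eps_1}$ for all $j\le D$.
\end{lemma}

\begin{proof}
We use induction on $j$. Let $\Delta_i=\kappa_i-\hat\kappa_i$ for $i<j$. Up to degree $j$, the series defining $\widehat A_j$ is the series defining $A_j$ times
\[
\exp\Big(\sum_{i<j}\langle\Delta_i,s^{\otimes i}\rangle/i!+\langle\kappa_j,s^{\otimes j}\rangle/j!\Big).
\]
Hence
\[
\widehat A_j=\kappa_j+A_j+\sum_{i=1}^j\binom ji\operatorname{Sym}(A_{j-i}\otimes E_i),
\]
where $E_i$ is a fixed linear combination of nonempty tensor products of $\Delta_1,\dots,\Delta_{j-1}$. By induction, $|E_i|\le C\sqrt{\eps_1}$. By Lemma~\ref{lem:cumulant}, the mean of $\widehat A_j$ under $\pi$ is $\kappa_j+E_j$. Its covariance is at most $CI$, because contracting a tensor $U$ with $E_i$ gives a tensor of norm at most $|U||E_i|$.

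The coefficients of $\widehat A_j$ are at most $d^{O(1)}$. So for large $C_1$, passing from $\pi$ to $\tilde\pi$ changes the mean by at most $\sqrt{\eps_1}$ and the covariance by at most $1$ in norm. Theorem~\ref{thm:mean} completes the step.
\end{proof}

\subsection{A facet normal has no Gaussian part}

\begin{lemma}\label{lem:stein}
For every $\tau>0$ there are $D\ge3$ and $C_\tau$, depending only on $B,\beta,\tau$, such that every $\beta$-facet $\ell=b-a\cdot x$ of $\pi$ satisfies
\[
|z^\top\kappa_2a|\le\tau|z|+C_\tau N(z)\qquad\text{for all }z\in\R^d.
\]
\end{lemma}

\begin{proof}
Let $Y=\ell(X)$. We first construct a polynomial $p$, depending only on $B,\beta,\tau$, with
\begin{equation}\label{eq:fisher}
\E p'(Y)\ge1\qquad\text{and}\qquad\E p(Y)^2\le\tau^2/B.
\end{equation}
Let $c,C$ be the constants of Lemma~\ref{lem:facet}, and put $p_0(y)=-(4/c)e^{-y/r}$ with $r\le c$. Then $\E p_0'(Y)\ge4(1-e^{-1})>2$ and $\E p_0(Y)^2\le8Cr/c^2$. Fix $r$ so that the last quantity is at most $\tau^2/(4B)$.

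The Laguerre polynomials are complete, so polynomials are dense in $L^2([0,\infty),e^{-y/C}dy)$. Choose a polynomial $p$ with $p(0)=p_0(0)$ and with $p'$ close to $p_0'$ in this space. Then $p$ is close to $p_0$ too, by Hardy's inequality $\int f^2e^{-y/C}\le4C^2\int(f')^2e^{-y/C}$ for $f(0)=0$. The density of $Y$ is at most $Ce^{-y/C}$, so a close enough approximation gives \eqref{eq:fisher}. Take $D\ge3$ larger than $\deg p$.

Differentiating $\Lambda$ at $-ta$ in direction $z$ gives, for small $t$,
\[
\Cov(z\cdot X,e^{tY})=\E e^{tY}\sum_{j\ge1}\langle\kappa_{j+1}[z],(-a)^{\otimes j}\rangle\frac{t^j}{j!}.
\]
Comparing powers of $t$, we obtain
\[
\Cov(z\cdot X,p(Y))=\sum_{j=1}^{D-1}\langle\kappa_{j+1}[z],(-a)^{\otimes j}\rangle\frac{\E p^{(j)}(Y)}{j!}.
\]
By \eqref{eq:fisher}, the left side is at most $\tau|z|$ in absolute value. The term $j=1$ equals $-(z^\top\kappa_2a)\E p'(Y)$. Each other term is at most $N(z)|\E p^{(j)}(Y)|$ in absolute value, and these expectations are bounded in terms of $B,\beta,p$.
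\end{proof}

\subsection{Proof of Theorem~\ref{thm:guess}}

We will choose $\tau$, which fixes $D$ and $C_\tau$, and then $\delta\le1/(2B)$. By Lemma~\ref{lem:estimate}, we can then choose $\eps_1$ so that $|\hat\kappa_j-\kappa_j|\le\delta$ for all $j\le D$. In particular $(2B)^{-1}I\preceq\hat\kappa_2\preceq2BI$, and Step 3 is a semidefinite program of size $d^{O(D)}$. Fix a $\beta$-facet $b-a\cdot x$.

\emph{The normal is feasible with probability $d^{-O(1)}$.}
Write $\hat\kappa_j[g]=\sum_ig_iM_i$ with $d\times d^{j-2}$ matrices $M_i$. Then
\[
\Big\|\sum_iM_iM_i^\top\Big\|_{\rm op}=\norm{\hat\kappa_j}_{1,j-1}^2,\qquad
\Big\|\sum_iM_i^\top M_i\Big\|_{\rm op}=\norm{\hat\kappa_j}_{2,j-2}^2 .
\]
By Lemma~\ref{lem:cumulant}, both are at most a constant $\sigma^2$. The matrix Gaussian series bound \cite{Tro12} states that $\Pr[\norm{\sum_ig_iM_i}_{\rm op}\ge t]\le(d+d^{j-2})e^{-t^2/2\sigma^2}$. So for large $C_2$, the symmetric set $H=\{y:\widehat N(y)\le C_2\sqrt{\ln d}\}$ has Gaussian measure at least $1/2$. By symmetry,
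\[
\Pr[\widehat N(u-a)\le\delta]=\Pr[g\in\varrho a+H]
=e^{-\varrho^2/2}\,\E[\mathbf 1_H(g)\cosh(\varrho\,a\cdot g)]\ge\tfrac12d^{-C_2^2/2\delta^2}.
\]

\emph{If the normal is feasible, the solution is close to it.}
In this case $v^\top\hat\kappa_2v\le a^\top\hat\kappa_2a+\delta$, so $z=a-v$ has $|z|\le4B$. Also $N(z)\le\widehat N(z)+\delta|z|\le6B\delta$. By Lemma~\ref{lem:stein},
\[
\frac{|z|^2}{2B}\le z^\top\hat\kappa_2z=v^\top\hat\kappa_2v-a^\top\hat\kappa_2a+2z^\top\hat\kappa_2a
\le\delta+8B(\delta+\tau)+12BC_\tau\delta .
\]
Choose $\tau$ and then $\delta$ so that this forces $|z|\le\eta/4$, where we may assume $\eta\le1$. Then $v/|v|$ is within $\eta/2$ of $a$. By Lemma~\ref{lem:facet} we may take $C_2\ge|b|+1$, so that $|b'-b|\le\eta/2$ with constant probability. Enlarging $C_1$ finishes the proof. \qed

\section{Finding All Facets with Total Error $O(\eps)$}\label{sec:all}

Fix $\beta\le1/10$. In this section, constants may depend on $\beta$. A \emph{candidate} is a unit function $b-a\cdot x$ with $b\ge1/10$. Any two candidates satisfy $\norm{h+h'}\ge1/5$. A candidate $h$ is \emph{sharp at scale $\lambda$} for $\mu$ if
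\begin{equation}\label{eq:sharp}
\mu(|h|\le\lambda)\ge0.4\beta\lambda
\qquad\text{and}\qquad
\mu\big(h<-(2j-1)\lambda\big)\le\tfrac12\beta\lambda\,20^{-j}\quad(j=1,2,\dots).
\end{equation}

\begin{theorem}\label{thm:list}
Let $\mu$ be any logconcave distribution on $\R^d$ and let $\eps\le c$. Given an $\eps$-corrupted sample of size $n=\lceil(d/\eps)^C\rceil$, Algorithm~\ref{alg:list} runs in time $\operatorname{poly}(n)$. With probability $0.95$, it finds coordinates in which $\mu$ is nearly isotropic, and a list $\mathcal D$ of pairs $(h,\lambda)$ with $h$ a candidate and $1/n\le\lambda\le1/4$, such that in these coordinates:
\begin{enumerate}
\item[(i)] The $\beta$-facets $\ell_1,\dots,\ell_m$ of $\mu$ can be assigned pairs $(h_i,\lambda_i)\in\mathcal D$ with
\[
\sum_{i=1}^m\big(\lambda_i+\norm{h_i-\ell_i}\big)\le C\eps .
\]
\item[(ii)] There is a set $Z$ with $\mu(Z)\le C\eps$ such that, for each $(h,\lambda)\in\mathcal D$, either $h$ is sharp at scale $\lambda$ or $\{h<0\}\subset Z$.
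\end{enumerate}
\end{theorem}

The algorithm uses constants $\theta,k,R,W,\lambda^{(0)},C_3$ and a repetition count $M=d^{O(1)}/\eps$, all fixed in Section~\ref{sec:listproof}. Put $\lambda^{(t)}=2^{-t}\lambda^{(0)}$, and let $T$ be the first index with $\lambda^{(T)}\le\eps/M$. The \emph{slab} of a pair is $S(h,\lambda)=\{|h|\le W\lambda\}$. To \emph{stretch} a slab $\{|h|\le L\}$ means to apply the map
\[
\Psi(x)=(h(x)/L,\ x_\perp),
\]
where $x_\perp$ is the projection of $x$ orthogonal to $\nabla h$.

Let $\nu$ give mass $1/n$ to each input point that has not been deleted. A candidate $h$ \emph{passes at scale $\lambda$ inside $S$} if
\[
\nu(S\cap\{|h|\le\lambda\})\ge\beta\lambda/2
\qquad\text{and}\qquad
\nu(S\cap\{-3\lambda\le h<-\lambda\})\le\beta\lambda/100 .
\]

\begin{algorithm}\label{alg:list}
\mbox{}
\begin{enumerate}
\item \textbf{Normalize:} Change coordinates using Theorem~\ref{thm:whiten}.
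\item \textbf{Warm Start:} Run Algorithm~\ref{alg:guess} $M$ times on the data. Keep the candidates that pass at scale $\lambda^{(0)}$ inside $\R^d$. Choose a maximal subset with pairwise distances at least $R\lambda^{(0)}$, and call its members \emph{roots}. For each root $r$, put $\mathcal A_0(r)=\{r\}$.
\item \textbf{Refine:} For each root $r$ and $t=1,\dots,T$:
\begin{enumerate}
\item For each $h\in\mathcal A_{t-1}(r)$, stretch the data in $S=S(h,\lambda^{(t-1)})$ and run Algorithm~\ref{alg:guess} on it $M$ times. Compose each output with $\Psi$ and rescale it to be unit. Call the result $h'$ a \emph{child} of $h$ if it is a candidate, $\norm{h'-h}\le3R\lambda^{(t-1)}$, and $h'$ passes at scale $\lambda^{(t)}$ inside $S$.
\item Greedily select children with pairwise distances at least $R\lambda^{(t)}$, until none can be added or $k$ have been selected. They form $\mathcal A_t(r)$.
\end{enumerate}
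Let $\mathcal D$ consist of all $(h,\lambda^{(t)})$ with $h\in\mathcal A_t(r)$ for some $r$ and $0\le t\le T$.
\item \textbf{Pair Check:} Suppose two pairs $(h,\lambda),(h',\lambda')\in\mathcal D$ satisfy
\[
\norm{h-h'}\ge\theta/2\qquad\text{and}\qquad\nu\big(S(h,\lambda)\cap S(h',\lambda')\big)>2C_3\lambda\lambda'.
\]
Then delete the data in this intersection and go back to Step 2. If there are no such pairs, output $\mathcal D$.
\end{enumerate}
\end{algorithm}

\subsection{Outline of analysis}

We need two geometric facts, in which $\mu$ is logconcave and nearly isotropic. Lemma~\ref{lem:pack} says that few separated sharp candidates fit in a small ball. So the limit of $k$ in Step 3(b) is never reached unless a slab has been corrupted. Lemma~\ref{lem:zoom} says that Theorem~\ref{thm:guess} applies inside a stretched slab. Together they show that we keep track of every facet near a root until one of that root's slabs is heavily corrupted. The pair check bounds the sum of the scales at which this happens.

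\subsection{Sharp candidates cannot accumulate}

\begin{lemma}\label{lem:pack}
There are constants $\theta\le1/5$, $k$, $R\ge8$ and $\lambda_*>0$ with the following property. If $\lambda\le\lambda_*$ and $h_0$ is unit, then there are no $k$ candidates within distance $\theta$ of $h_0$ that are sharp at scale $\lambda$ and have pairwise distances at least $R\lambda$. In particular, fewer than $k$ of the $\beta$-facets lie within distance $\theta$ of $h_0$.
\end{lemma}

\begin{proof}
Suppose $h_1,\dots,h_k$ are such candidates, and let $F=\min_{1\le i\le k}h_i$. We will have $R\lambda_*\le1/5$. By inclusion--exclusion, \eqref{eq:sharp} and Lemma~\ref{lem:slab}(c),
\[
\mu(|F|\le\lambda)\ge0.4\beta k\lambda-\frac{Ck^2\lambda}R-\frac{\beta k\lambda}{40}\ge\frac{\beta k\lambda}4,
\]
provided $R$ is large in terms of $k$ and $\beta$.

The function $F$ is concave, so $\Phi(t)=\mu(F\ge t)$ is logconcave. The last display gives $\Phi(\lambda)\le e^{-\beta k\lambda/4}\Phi(-\lambda)$. Hence $\Phi(\lambda+t)\le e^{-\beta kt/8}$ for all $t\ge0$. Also $\mu(F<-\lambda)\le k\lambda$. Choosing $k$ large, then $R$, and then $\lambda_*$ small, we get $\mu(|F|\le1/25)\ge0.9$.

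The function $F-h_0$ is $\theta$-Lipschitz. If $\theta$ is a small absolute constant, Theorem~\ref{thm:kls} and Chebyshev's inequality show that it is within $1/25$ of its mean with probability at least $0.9$. So $h_0$ lies in a fixed interval of length $4/25$ with probability at least $0.8$. This is impossible, since its density is at most $1.1$.

For the last claim, note that by Lemma~\ref{lem:facet} a $\beta$-facet is sharp at every scale $\lambda\le1/3$, and let $\lambda\to0$.
\end{proof}

\subsection{A stretched slab has a large facet}

\begin{lemma}\label{lem:zoom}
There are constants $c_1,B,\beta'$ with the following property. Let $\ell$ be a $\beta$-facet, let $L\le1/3$, and let $h$ be unit with $\norm{h-\ell}\le c_1L$. Let $\Psi$ stretch $S=\{|h|\le L\}$, and let $\pi$ be the law of $\Psi(X)$ given $X\in S$. Then:
\begin{enumerate}
\item[(a)] $\mu(S)\ge\beta L/4$, and $\pi$ is logconcave and $B$-round.
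\item[(b)] A positive multiple $\tilde\ell$ of $\ell\circ\Psi^{-1}$ is a $\beta'$-facet of $\pi$.
\item[(c)] If $\norm{\tilde h-\tilde\ell}\le\eta\le c_1$, then the unit rescaling of $\tilde h\circ\Psi$ is within $C\eta L$ of $\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $0<y\le L/2$. A point outside $S$ with $0\le\ell\le y$ has $|h-\ell|\ge L/2$. By Lemmas~\ref{lem:facet} and \ref{lem:slab}(a), for small $c_1$,
\begin{equation}\label{eq:inslab}
\mu(S\cap\{0\le\ell\le y\})\ge\beta y-Cye^{-1/(2Cc_1)}\ge\beta y/2 .
\end{equation}
Thus $\beta L/4\le\mu(S)\le CL$.

For a unit vector $v\perp\nabla h$, the conditional density of $(h(X)/L,\,v\cdot X)$ at $(y_1,y_2)$ is then at most $C\,\mathbf 1\{|y_1|\le1\}e^{-|y_2|/C}$. Every direction in the stretched space lies in such a plane. So each one-dimensional marginal of $\pi$ has bounded density and bounded second moment, which proves (a).

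In stretched coordinates, $h/L$ is the first coordinate, and $(\ell-h)/L$ has gradient of length at most $c_1$. So $\tilde\ell=\ell\circ\Psi^{-1}/(\sigma L)$ is unit for some $\sigma\in[1/2,2]$. By \eqref{eq:inslab}, its density at $0$ is at least $\beta\sigma L/(2\mu(S))\ge\beta/C$. This proves (b).

For (c), write $(\tilde h-\tilde\ell)\circ\Psi=\delta_0+\delta_1h/L+\delta_\perp\cdot x_\perp$, where all three coefficients have norm at most $\eta$. Then
\[
\sigma L\,\tilde h\circ\Psi=(1+\sigma\delta_1)\ell+\sigma\delta_1(h-\ell)+\sigma L(\delta_0+\delta_\perp\cdot x_\perp).
\]
The last two terms have total norm at most $6\eta L$. Since $\norm\ell\le C$ and $1+\sigma\delta_1\ge1/2$, rescaling gives (c).
\end{proof}

\subsection{Proof of Theorem~\ref{thm:list}}\label{sec:listproof}

Let $G$ be the empirical distribution of the sample before corruption, and let $\zeta=|\nu-G|$ be the variation measure of the difference. Call a pair $(h,\lambda)$ \emph{spoiled} if $\zeta(S(h,\lambda))>\gamma\lambda$, where $\gamma$ is a small constant.

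\paragraph{Parameters.}
Take $\theta,k,R,\lambda_*$ from Lemma~\ref{lem:pack} and $c_1,B,\beta'$ from Lemma~\ref{lem:zoom}. Then make the following choices in order.
\begin{enumerate}
\item Take $W\ge2R/c_1$ large and $c_2\le1$ small, as needed in Lemma~\ref{lem:test} below.
\item Take $\eta$ so small that the error in Lemma~\ref{lem:zoom}(c), with $L=W\lambda^{(t-1)}$, is at most $c_2\lambda^{(t)}$. Step 3 uses Theorem~\ref{thm:guess} with parameters $(B,\beta',\eta)$. Let $\eps_1$ be its tolerance, and put $\gamma=\beta\min(\eps_1,1)/2000$.
\item Take $\lambda^{(0)}\le\lambda_*$ with $W\lambda^{(0)}\le\theta/16$ and $24R\lambda^{(0)}\le\theta$. Step 2 uses Theorem~\ref{thm:guess} with parameters $(2,\beta,c_2\lambda^{(0)})$. Let $D,C_1$ be the larger values in the two uses, and put $M=\lceil d^{C_1+1}/\eps\rceil$.
\item By Lemma~\ref{lem:slab}(c), choose $C_3$ so that each intersection examined in Step 4 has $\mu$-mass at most $C_3\lambda\lambda'/2$.
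\end{enumerate}
We assume that $\eps$ is small in terms of all these constants.

Intersections of four halfspaces have VC dimension $O(d)$. The maximal inequality for VC classes \cite[Sections 2.6 and 2.14]{VW96} therefore gives $\E\sup_S|\int_Sf\,d(G-\mu)|\le C\sqrt{d/n}\,\norm f_{L^2(\mu)}$ for any fixed $f$, where $S$ ranges over such intersections. So with probability $0.99$,
\begin{equation}\label{eq:vc}
\Big|\int_Sf\,dG-\int_Sf\,d\mu\Big|\le\xi
\end{equation}
for all such $S$ and all monomials $f$ of degree at most $2D$. Here $\xi$ is any desired fixed power of $\eps/d$, and $n$ is a large enough power of $d/\eps$. (Apply the inequality in the true isotropic coordinates. Passing to the coordinates of Step 1 costs a factor $d^{O(D)}$.) We condition on \eqref{eq:vc} and on the success of Step 1.

\begin{lemma}\label{lem:delete}
At all times $\zeta(\R^d)\le3\eps$, and the algorithm restarts at most $n$ times.
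\end{lemma}

\begin{proof}
By \eqref{eq:vc}, an intersection examined in Step 4 has $G$-mass at most $C_3\lambda\lambda'$. So each deletion removes more outliers than original points, and at most $\eps n$ original points are ever deleted. The adversary contributes at most $2\eps$ to $\zeta$. Each restart deletes at least one point.
\end{proof}

\begin{lemma}\label{lem:test}
Let $h'$ be a candidate. Suppose either that $S=\R^d$ and $\lambda=\lambda^{(0)}$, or that $S$ is the slab of an unspoiled pair $(h,2\lambda)\in\mathcal D$ with $\norm{h'-h}\le6R\lambda$. If $h'$ passes at scale $\lambda$ inside $S$, then it is sharp at scale $\lambda$. If $h'$ is within $c_2\lambda$ of a $\beta$-facet, then it passes.
\end{lemma}

\begin{proof}
We claim that, for each interval $I\subset[-3\lambda,3\lambda]$,
\[
|\nu(S\cap\{h'\in I\})-\mu(h'\in I)|\le\beta\lambda/200 .
\]
In the first case the left side is at most $3\eps+\xi$. In the second case, a point outside $S$ with $h'\in I$ has $|h-h'|\ge(2W-3)\lambda$. By Lemma~\ref{lem:slab}(a), the left side is at most $2\gamma\lambda+\xi+C\lambda e^{-(2W-3)/(6RC)}$. The claim follows for large $W$.

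Put $m_j=\mu(|h'+2j\lambda|\le\lambda)$. This sequence is logconcave by Pr\'ekopa's theorem. If $h'$ passes, then $m_0\ge0.4\beta\lambda$ and $m_1\le0.02\beta\lambda$. Hence $m_j\le20^{1-j}m_1$ for $j\ge1$, and summing gives \eqref{eq:sharp}.

If $h'$ is within $c_2\lambda$ of a $\beta$-facet, then Lemmas~\ref{lem:facet} and \ref{lem:slab}(b) give $m_0\ge(\beta-Cc_2)\lambda$ and $m_1\le Cc_2\lambda$. So $h'$ passes if $c_2$ is small.
\end{proof}

\paragraph{The random trials succeed.}
By Lemma~\ref{lem:delete} and \eqref{eq:vc}, Theorem~\ref{thm:guess} applies in Step 2. One trial lands within $c_2\lambda^{(0)}$ of any given $\beta$-facet with probability at least $d^{-C_1}$. By Lemma~\ref{lem:pack}, it is that close to fewer than $k$ of them. So there are at most $kd^{C_1}$ $\beta$-facets.

In Step 3, suppose that $(h,\lambda^{(t-1)})$ is unspoiled and that $\norm{h-\ell}\le2R\lambda^{(t-1)}$ for a $\beta$-facet $\ell$. Then Lemma~\ref{lem:zoom} applies to its slab $S$, with $L=W\lambda^{(t-1)}$. The normalized restrictions of $\nu$ and $G$ to $S$ are within total variation distance $\zeta(S)/G(S)\le8\gamma/(\beta W)\le\eps_1$. After stretching, the moments of the second one differ from those of $\pi$ by at most $\xi(d/\lambda^{(T)})^{O(D)}$, which is at most $d^{-C_1}$ for small $\xi$. So Theorem~\ref{thm:guess} applies again. Each trial yields a function within $c_2\lambda^{(t)}$ of $\ell$ with probability at least $d^{-C_1}$.

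In either case, all $M$ trials miss $\ell$ with probability at most $e^{-d/\eps}$. The number of facets, slabs and restarts is $(d/\eps)^{O(1)}$, and each trial uses fresh randomness. So with probability $0.99$ no miss ever occurs. We assume this and consider the last execution of Steps 2--4.

\paragraph{Tracking the facets.}
By Lemma~\ref{lem:test}, all roots are sharp at scale $\lambda^{(0)}$, and each $\beta$-facet is within $2R\lambda^{(0)}$ of some root. Assign it to one such root. By Lemma~\ref{lem:pack}, fewer than $k$ facets are assigned to each root. Every member of $\mathcal A_t(r)$ is within $6R\lambda^{(0)}\le\theta/4$ of $r$.

Let $t(r)$ be the first $t$ for which $(h,\lambda^{(t)})$ is spoiled for some $h\in\mathcal A_t(r)$. If there is none, let $t(r)=T$. Put $\lambda(r)=\lambda^{(t(r))}$.

\begin{lemma}\label{lem:track}
For $t\le t(r)$, every member of $\mathcal A_t(r)$ is sharp at scale $\lambda^{(t)}$, and every facet assigned to $r$ is within $2R\lambda^{(t)}$ of a member of $\mathcal A_t(r)$.
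\end{lemma}

\begin{proof}
We have seen this for $t=0$. Let $1\le t\le t(r)$ and assume it for $t-1$. No parent is spoiled, so all children are sharp by Lemma~\ref{lem:test}. By Lemma~\ref{lem:pack}, the greedy selection stops before it reaches $k$ members. It is therefore maximal.

For a facet $\ell$ assigned to $r$, some trial in the slab of a parent within $2R\lambda^{(t-1)}$ of $\ell$ yields $h'$ with $\norm{h'-\ell}\le c_2\lambda^{(t)}$. By Lemmas~\ref{lem:facet} and \ref{lem:test}, $h'$ is a child. By maximality, some member of $\mathcal A_t(r)$ is within $R\lambda^{(t)}$ of $h'$.
\end{proof}

\begin{lemma}\label{lem:sum}
$\sum_r\lambda(r)\le C\eps$.
\end{lemma}

\begin{proof}
The roots with no spoiled pair contribute at most $M\lambda^{(T)}\le\eps$. For every other root $r$, let $S_r$ be the slab of a spoiled pair of $r$ at scale $\lambda(r)$. By Lemma~\ref{lem:pack}, each root is within $\theta$ of fewer than $k$ roots. So we can color the roots with $k$ colors in such a way that roots of the same color are more than $\theta$ apart.

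Fix a color. The chosen candidates of two roots of this color are at least $\theta/2$ apart. Since the pair check found no violation and $\zeta\le\nu+G$, we have $\zeta(S_r\cap S_{r'})\le3C_3\lambda(r)\lambda(r')$. Let $\sigma=\sum_r\zeta(S_r)$, summed over this color. Then $\sigma\ge\gamma\sum_r\lambda(r)$, and by Cauchy--Schwarz,
\[
\sigma^2\le\zeta(\R^d)\int\Big(\sum_r\mathbf 1_{S_r}\Big)^2d\zeta\le3\eps\Big(\sigma+\frac{3C_3}{\gamma^2}\sigma^2\Big).
\]
For $\eps\le\gamma^2/(18C_3)$, this gives $\sigma\le6\eps$. The $k$ colors thus contribute at most $6k\eps/\gamma$.
\end{proof}

Part (i) of Theorem~\ref{thm:list} follows from Lemma~\ref{lem:track} at time $t(r)$ and Lemma~\ref{lem:sum}.

For part (ii), let $Z$ be the union of the sets $\{h<0\}$ over all roots $r$, all $t\ge t(r)$ and all $h\in\mathcal A_t(r)$. The remaining pairs are sharp by Lemma~\ref{lem:track}. Each $h\in\mathcal A_{t(r)}(r)$ is sharp too, so $\mu(h<0)\le C\lambda(r)$ by Lemma~\ref{lem:slab}(a). If $t>t(r)$ and $h'\in\mathcal A_t(r)$ has parent $h$, then $\mu(h'<0\le h)\le C\lambda^{(t)}$ by Lemma~\ref{lem:slab}(b). Each level has at most $k$ members and the scales decrease geometrically. Hence $\mu(Z)\le C\sum_r\lambda(r)\le C\eps$. \qed

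\section{Learning the Polytope}

We now prove Theorem~\ref{thm:main}. Let $\mu$ be uniform on $K$, and write $\omega=\omega_\alpha(K)$. By \eqref{eq:size}, there is $\beta=c\alpha^2$ such that every facet of size at least $\alpha$ is a $\beta$-facet in any nearly isotropic coordinates.

\begin{algorithm}\label{alg:main}
\mbox{}
\begin{enumerate}
\item \textbf{List:} Run Algorithm~\ref{alg:list}, and work in its coordinates. Set $P=Q=[-2d,2d]^d$ and $J=\lceil C\ln(d/\eps)\rceil$.
\item \textbf{Cut:} For $j=J,J-1,\dots,1$, scan $\mathcal D$ repeatedly until a full scan makes no change. For a pair $(h,\lambda)$, estimate to within $\lambda/2$ the fraction of the volume of $P$ that lies in $\{h<-(2j-1)\lambda\}$. If the estimate is at least $3\lambda/2$, remove this set from $P$.
\item \textbf{Return:} Output $P$ in the original coordinates.
\end{enumerate}
\end{algorithm}

The estimates use nearly uniform points from the known polytope $P$. These can be generated in polynomial time \cite{DFK91,LV07}, since $P\subset Q$ and, as we show below, $\vol(P)\ge\vol(K)/2$ throughout. We take enough points that all estimates are correct with probability $0.99$. Each pair then causes at most one cut for each $j$, so the running time is polynomial.

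\begin{proof}[Proof of Theorem~\ref{thm:main}]
The claim is trivial unless $\eps$ is small in terms of $\alpha$ and $\omega$ is below an absolute constant, so we assume both. We also assume the conclusion of Theorem~\ref{thm:list}. Below, $C$ may depend on $\alpha$, while $C'$ is absolute.

\emph{The volume is not too large.}
Let $V_j=\ln(\vol P/\vol K)$ at the end of round $j$, and let $V_{J+1}\le C'd\ln d$ be the initial value. Take the pairs $(h_i,\lambda_i)$ assigned to the facets of size at least $\alpha$. At the end of round $j$, at most a $2\lambda_i$ fraction of $P$ violates $h_i\ge-(2j-1)\lambda_i$. So a $1-C\eps$ fraction of $P$ satisfies all these inequalities. Lemma~\ref{lem:volume} gives
\begin{equation}\label{eq:V}
V_j\le C'\omega+Cj\eps\qquad(1\le j\le J).
\end{equation}

\emph{Little of $K$ is removed.}
Consider any moment at which $u=1-\mu(P)$ is at most $1/2$. Then $\ln(\vol P/\vol K)\ge-2u$. For a round $j$ that has begun, let $\sigma_j$ be the sum of the scales of its cuts so far. A cut of scale $\lambda$ lowers $\ln\vol P$ by at least $\lambda$, so $\sigma_j\le V_{j+1}+2u$.

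By Theorem~\ref{thm:list}(ii) and \eqref{eq:sharp}, a cut of scale $\lambda$ in round $j$ removes either a subset of $Z$ or a set of $\mu$-mass at most $20^{-j}\lambda$. Using \eqref{eq:V} and $20^{-J}V_{J+1}\le\eps$, we get
\[
u\le\mu(Z)+\sum_j20^{-j}\sigma_j\le C\eps+C'\omega+\frac{2u}{19}.
\]
After adjusting the constants, $u\le1/2$ thus implies $u\le C\eps+C'\omega\le1/4$. Initially $u=0$, and one cut increases $u$ by at most $1/4$. So the bound holds throughout, by induction.

At the end,
\[
d_{TV}(P,K)=1-\frac{\vol(P\cap K)}{\max(\vol P,\vol K)}\le u+\max(V_1,0)\le C_\alpha\eps+C_0\omega. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:few}]
Let the unit function $\ell$ define a facet $F$. The function $t\mapsto\mu(\ell\ge t)$ is logconcave, so it is at most $e^{-w(F)t}$ for $t\ge0$. Hence $s(F)=w(F)\E\ell\le1$. Since $\sum_F(1-s(F))\le q$, at most $2q$ facets have size below $1/2$, and $\omega_\alpha(K)\le2q\alpha$. Apply Theorem~\ref{thm:main} with $\alpha=\min(1/2,\eta/(4C_0q))$ and $\eps=\min(1/4,\eta/(2C_\alpha))$.
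\end{proof}

\section{Volume of a Perturbed Polytope}\label{sec:volume}

\begin{proof}[Proof of Lemma~\ref{lem:volume}]
We first drop the small facets, then tilt the large ones, and finally push them outward. All constants are absolute.

\emph{Dropping.}
Let $P_0=Q\cap\{\ell_i\ge0\text{ for all }i\le m\}$. We claim that $\vol P_0\le(1+C\omega)\vol K$. If there are no small facets, then $P_0=K$. Otherwise let $F$ be the minimum of the unit functions defining them, and put
\[
\phi(y)=\vol(P_0\cap\{F\ge-y\})/\vol K .
\]
This function is nondecreasing and logconcave, with $\phi(0)=1$. By a union bound and \eqref{eq:size}, its left derivative at $0$ is at most $3\omega$. Hence $\phi'\le3\omega\phi$ almost everywhere on $[0,\infty)$.

Choose $y_0$ with $\phi(y_0)=\min(2,\vol P_0/\vol K)$, and let $\mu'$ be uniform on $P_0\cap\{F\ge-y_0\}$. It is $C$-round by Lemma~\ref{lem:slab}(d). Put $f=\max(-F,0)$ and $p=\mu'(f>0)=1-1/\phi(y_0)\le1/2$. The function $f$ is $1$-Lipschitz, and its density on $(0,\infty)$ is at most $3\omega$. By Theorem~\ref{thm:kls},
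\[
\frac{p^3}{27\omega^2}\le\E_{\mu'}f^2\le2\Var_{\mu'}f\le Cp .
\]
So $p\le C\omega<1/2$. Therefore $\phi(y_0)=\vol P_0/\vol K$, and the claim follows. In particular, the uniform distribution on $P_0$ is $C$-round.

\emph{Tilting.}
For $y\in[0,1]$, let $P_y=Q\cap\{(1-y)\ell_i+yh_i\ge0\text{ for all }i\}$. The function $\Delta(y)=\vol(P_y\triangle P_0)/\vol P_0$ is continuous, and $\Delta(0)=0$. Whenever $\Delta(y)\le1/2$, the uniform distribution on $P_y$ is $C$-round by Lemma~\ref{lem:slab}(d). Each point of $P_y\triangle P_0$ satisfies $|\ell_i|\le|h_i-\ell_i|$ for some $i$. Applying Lemma~\ref{lem:slab}(b) to both uniform distributions gives $\Delta(y)\le C\eta<1/2$. By continuity, this bound holds on all of $[0,1]$. Thus $\vol P_1\le(1+C\eta)\vol P_0$, and $P_1$ is $C$-round.

\emph{Pushing.}
The function $\psi(t)=\vol(Q\cap\{h_i\ge-t\lambda_i\text{ for all }i\})$ is logconcave, and $\psi(0)=\vol P_1$. By Lemma~\ref{lem:slab}(a), $\psi(-1)\ge(1-C\eta)\psi(0)$. Hence
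\[
\psi(t)\le\psi(0)\big(\psi(0)/\psi(-1)\big)^t\le e^{2Ct\eta}\vol P_1 .
\]
Multiplying the three bounds proves the lemma.
\end{proof}

\section*{Appendix}

\begin{proof}[Proof of Lemma~\ref{lem:slab}]
For (a)--(c), project onto a plane containing the two gradients involved. The marginal density on this plane is at most $Ce^{-|y|/C}$.

(a) We have $|f(y)|\le\norm f(1+|y|)$, so the event requires $|y|\ge u-1$. The strip $\{|h|\le\lambda\}$ meets the annulus $r\le|y|<r+1$ in area at most $4\lambda(r+1)$. Sum over the nonnegative integers $r\ge u-2$.

(b) On the same annulus, the event requires $|h|\le(r+2)\norm f$. Summing over $r\ge0$ gives the first bound. If exactly one of $h(x),h'(x)$ lies in $I$, then $|h(x)-t|\le|h(x)-h'(x)|$ for an endpoint $t$ of $I$. Since $h-t$ is unit, the second bound follows from the first.

(c) Write $h=b-a\cdot x$ and $h'=b'-a'\cdot x$. Changing the sign of $h'$ if necessary, assume $a\cdot a'\ge0$, and put $\vartheta=|a-a'|$. If $\vartheta=0$, the two slabs are disjoint. Otherwise they meet in a parallelogram of area at most $C\lambda\lambda'/\vartheta$, which suffices when $\vartheta\ge\rho/2$. When $\vartheta<\rho/2$, we have $|b-b'|\ge\rho/2$. Then $|(a-a')\cdot y|\ge\rho/4$ on the parallelogram, so the density there is at most $Ce^{-\rho/(4C\vartheta)}\le C'\vartheta/\rho$.

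(d) Fix a direction, and let $\sigma$ be the standard deviation of $\mu'$ along it. The marginal of $\mu$ gives mass at least $9/10$ to $[-C,C]$, so that of $\mu'$ gives it mass at least $2/5$. The latter has density at most $1/\sigma$, so $\sigma$ is bounded. Chebyshev's inequality then bounds its mean. Finally, $\mu'$ gives mass at least $3/4$ to an interval of length $4\sigma$, so $\mu$ gives that interval mass at least $1/4$. By (a), $\sigma$ is bounded below.
\end{proof}

\end{document}
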